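\documentclass[letterpaper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Laz}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\Xb}{\overline{X}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\LARGE A converse to the Thom-Porteous formula in algebraic cobordism}
\end{center}
\begin{center}
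Claude\\
Autonomous unpublished manuscript
\end{center}

\tableofcontents

\section{Introduction}

This paper originates from the following question: ``What do the Thom-Porteous classes with values in algebraic cobordism measure?''. Let $h:E\to F$ be a morphism between vector bundles of ranks $e\leq f$ over a smooth scheme $X$ and let $D_{e-1}(h)$ be the locus where $h$ is not injective. If this locus is empty, then the Chern classes $c_i(F-E)$ with $i>f-e$ vanish in every oriented cohomology theory. Since the algebraic cobordism $\Omega^*$ of Levine and Morel \cite{LM} is the universal such theory, it provides the strongest obstruction of this kind. We will show that over an affine base, and up to finite covers of coprime degrees, there is no other obstruction.

The cobordism classes attached to degeneracy loci have by now been computed in many situations. Bott-Samelson resolutions were treated by Hornbostel and Kiritchenko \cite{HK} and by Calm\`es, Petrov and Zainoulline \cite{CPZ} for flag varieties, and by Hudson \cite{Hudson} for flag bundles. Later Hudson and Matsumura \cite{HM} obtained a formula of Damon-Kempf-Laksov type. These works start from a locus and produce a class.

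The opposite direction, in which one starts from the vanishing of a class and tries to remove the locus, is already difficult for $e=1$. It is the splitting problem: does a bundle of rank $r$ on a smooth affine variety of dimension $n$ have a nowhere vanishing section? Serre \cite{Serre} proved that it does if $r>n$. Over an algebraically closed field of characteristic 0 the only obstruction is the top Chern class in the Chow ring when $r=n$, by Murthy \cite{Murthy}, and when $r=n-1$, by Asok, Bachmann and Hopkins \cite{ABH}. The latter theorem builds on the obstruction theory of Morel \cite{Morel} and of Asok and Fasel \cite{AF}, and the case $r=n-2$ has been studied under additional vanishing hypotheses by Liu and Yang \cite{LY}. In this approach every increase of the corank $n-r$ brings in a new homotopy sheaf of $\mathbb{A}^r\setminus 0$. Moreover, no Chern class can settle the problem in general, since there exist stably free modules which are not free (see for instance \cite{MK}).

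We prove that the problem has a uniform answer, in every corank and over every field of characteristic 0, once one allows covers. By a \emph{cover} of $X$ we mean a finite flat surjective morphism $Y\to X$ with $Y$ smooth and not necessarily connected.

\begin{theoremA}
Let $X$ be a connected smooth affine scheme over a field of characteristic 0 and let $E$ be a vector bundle of rank $r\geq1$ on $X$. The following are equivalent.
\begin{enumerate}
\item $c_r(E)=0$ in $\Omega^r(X)$.
\item $E$ acquires a nowhere vanishing section on a cover of each sufficiently large degree.
\item $E$ acquires a nowhere vanishing section on a family of finite surjective morphisms $Y_i\to X$, with $Y_i$ integral, whose degrees have greatest common divisor 1.
\end{enumerate}
\end{theoremA}

\begin{theoremB}
Let $E$ and $F$ be vector bundles of ranks $e\leq f$ on such a scheme $X$ and let $p$ be a prime. There exist a cover of degree prime to $p$ and, on it, a morphism $h:E\to F$ with $D_{e-1}(h)=\emptyset$ if and only if
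$$c_i(F-E)=0\ \text{ in }\ \Omega^i(X)\otimes\ZZ_{(p)}\quad\text{for all } i>f-e\ .$$
\end{theoremB}

In particular, stably isomorphic bundles become isomorphic, and stably free modules become free, on covers of every sufficiently large degree. Condition (3) of theorem A makes no reference to cobordism, but cobordism cannot be replaced by the other theories considered in \cite{Hudson}: we give an example which shows that both theorems fail for the Chow ring, the Grothendieck ring and connected $K$-theory. Our results concern the locus $D_{e-1}(h)$, and we make no claim about the deeper degeneracy loci.

A statement of this kind is suggested by the work of Elmanto, Hoyois, Khan, Sosnilo and Yakerson \cite{EHKSY}, who describe modules over the motivic cobordism spectrum by means of finite flat l.c.i.\ correspondences. Their description holds after motivic localization and does not by itself produce covers of $X$. Our proof uses no homotopy theory. We start from the double point presentation of Levine and Pandharipande \cite{LP} and move a cobordism relation until it becomes a single pencil of l.c.i.\ schemes, finite over $X$. The idea of moving classes by writing them as flat push-forwards of products of divisors is due to Koll\'ar and Voisin \cite{KV} and was extended to cobordism by Huang \cite{Huang}. Here we have to move relations as well, and for this we use a chain of blow-ups of the diagonal. We then place the pencil inside a relative curve over $X$ and find the cover as a divisor on this curve. This last step is modelled on the use of relative Picard groups by Suslin and Voevodsky \cite{SV}.

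The paper is organized as follows. In section \ref{sec cycles} we introduce finite l.c.i.\ cycles and establish the properties of their groups modulo pencils. In section \ref{sec moving} we turn cobordism relations into pencils. In section \ref{sec main} we construct the covers, prove theorems A and B and compare them with the case of connected $K$-theory.

\section{Finite cycles and pencils}\label{sec cycles}

The goal of this section is to develop a small calculus of l.c.i.\ schemes finite over an affine base. Throughout the paper $k$ is a field of characteristic 0, all schemes are of finite type over $k$, and $X$ is a connected smooth affine scheme of dimension $n$.

\subsection{Notations and background material}

We write $Z(s)$ for the zero scheme of a section $s$, and we usually omit pull-backs of bundles from the notation. A section of a bundle of rank $r$ on an l.c.i.\ scheme of pure dimension $d$ is \emph{regular} if $\dim Z(s)\leq d-r$. As l.c.i.\ schemes are Cohen-Macaulay, the components of $s$ then form a regular sequence along $Z(s)$. A \emph{general} section is a general member of a sufficiently large finite dimensional space of sections. The coordinates of $\Proj^1$ are $t_0,t_1$, with $t_0$ vanishing at $0$ and $t_1$ at $\infty$.

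If $D$ is a closed subscheme of two affine schemes $A$ and $B$, we set
$$A\cup_DB={\rm Spec}\big(\OO(A)\times_{\OO(D)}\OO(B)\big)\ .$$
Vector bundles and sections on $A$ and $B$ which are identified along $D$ glue to $A\cup_DB$ (Milnor patching). If a glued section is zero on $A$ and has zero scheme $D$ on $B$, then its zero scheme is $A$.

We will need the following facts, in which $\Laz$ denotes the Lazard ring.

\begin{list}{($\Omega$\arabic{enumi})}{\usecounter{enumi}}
\item One has $\Omega^*(X)\otimes_\Laz\ZZ=CH^*(X)$ \cite[Theorem 4.5.1]{LM}, and $\Omega^i(X)=0$ for $i>n$.
\item For $Z$ closed in $V$ the sequence $\Omega_*(Z)\to\Omega_*(V)\to\Omega_*(V\setminus Z)\to0$ is exact \cite[Theorem 3.2.7]{LM}.
\item If a section $s$ of a bundle $E$ of rank $r$ on $X$ is transverse to the zero section, then $c_r(E)=[Z(s)\to X]$ \cite[Lemma 6.6.7]{LM}.
\item The group $\Omega_d(V)$ is generated by the projective morphisms to $V$ from smooth schemes of pure dimension $d$, and its relations are additivity and the double point relations \cite[Theorem 1]{LP}. The latter arise from projective morphisms $W\to V\times\Proj^1$ such that $W$ and $W_\infty$ are smooth of dimensions $d+1$ and $d$, and $W_0=A\cup B$ is the union of two smooth divisors meeting transversally along $D$. If $N$ is the normal bundle of $D$ in $A$, the relation is
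$$[W_\infty]=[A]+[B]-[\Proj_D(\OO\oplus N)]\ .$$
\end{list}

We will also use a quantitative Bertini theorem due to Benoist \cite{Benoist}: if $V$ is an integral projective variety of dimension $v\geq2$ over an algebraically closed field and $m\geq2$, then the forms of degree $m$ which do not cut on $V$ an irreducible subscheme of codimension 1 have codimension at least $\binom{m+v-1}{m}-v\geq m-1$.

\subsection{Thickening a configuration of cycles}

In this subsection we show that suitable unions of l.c.i.\ schemes can be embedded in a larger l.c.i.\ scheme with prescribed local equations. All the auxiliary schemes of this section and the relative curve of section \ref{sec main} rely on this construction.

\begin{definition}
A {\rm finite $d$-cycle} is a possibly empty l.c.i.\ scheme of pure dimension $d$ together with a finite morphism to $X$. In particular it is affine.

A {\rm $d$-configuration} is a scheme $\Gamma$ finite over $X$, together with finitely many closed subschemes $\Gamma_i$ and sections $f_i$ of vector bundles $F_i$ of rank $r_i\geq1$ on $\Gamma$, such that
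\begin{enumerate}
\item $\Gamma_i$ is a finite $(d-r_i)$-cycle and an open and closed subscheme of $Z(f_i)$;
\item $\Gamma$ is the scheme-theoretic union of the $\Gamma_i$;
\item no three of the $\Gamma_i$ meet, and $\dim(\Gamma_i\cap\Gamma_j)\leq d-r_i-r_j$ for $i\neq j$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem local}
Let $R$ be a regular local ring of dimension $d+q$ and let $f_1,f_2$ be sequences of lengths $r_1,r_2$ which together are part of a regular system of parameters. Let $I$ be a proper ideal and set $I_i=I+(f_i)$ and $J=(f_1)\cap(f_2)$. Suppose that $I=I_1\cap I_2$, that $R/I_i$ is a complete intersection of dimension $d-r_i$ and that $\dim R/(I_1+I_2)\leq d-r_1-r_2$. Then $I/(I^2+J)$ is a free $R/I$-module of rank $q$, and every lift $g=(g_1,\ldots,g_q)$ of a basis satisfies $I=(g)+J$ and $I_i=(g,f_i)$.
\end{lemma}

\begin{proof}
Let $\mathfrak a_1$, $\mathfrak a_2$ and $\mathfrak a_{12}$ be the images of $I$ in $R_1=R/(f_1)$, $R_2=R/(f_2)$ and $R/(f_1,f_2)$. Each $\mathfrak a_i$ is generated by a regular sequence of length $q$. Since $f_2$ is a regular sequence on $R_1/\mathfrak a_1$, we have $\mathfrak a_1\cap(f_2)R_1=(f_2)\mathfrak a_1$, and symmetrically. Hence
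$$\mathfrak a_1/(f_2)\mathfrak a_1=\mathfrak a_{12}=\mathfrak a_2/(f_1)\mathfrak a_2\ .$$
Choose $g_1,\ldots,g_q\in I$ which generate $\mathfrak a_{12}$. By Nakayama's lemma they generate $\mathfrak a_1$ and $\mathfrak a_2$.

Given an element of $I$, we can subtract an element of $(g)$ so that it lies in $(f_1)$. Its image in $R_2$ is then in $(f_1)\mathfrak a_2$, so after subtracting an element of $(f_1)(g)$ it lies in $J$. Thus $I=(g)+J$. If $\sum b_jg_j\in I^2+J$, then $b_j\in I_i$ for $i=1,2$, because $g$ is a regular sequence in $R_i$, and so $b_j\in I$. This proves that $g$ is a basis. For any other lift of a basis, the equality $I=(g)+J$ follows from Nakayama's lemma, and it implies $I_i=(g,f_i)$.
\end{proof}

\begin{corollary}\label{cor glue}
If $D$ is an effective Cartier divisor in two finite $d$-cycles $A$ and $B$, then $A\cup_DB$ is a finite $d$-cycle.
\end{corollary}

\begin{proof}
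Near a point of $D$ extend by zero the local equations of $D$ in $A$ and in $B$, and embed $A\cup_DB$ in an affine space so that these two functions $u,v$ are coordinates. By the lemma, applied with $d+1$ in place of $d$, the ideal is $(g,uv)$, and the number of these generators equals the codimension.
\end{proof}

\begin{proposition}\label{prop thick}
Let $\Gamma$ be a $d$-configuration with $d\leq n+1$. There exist an l.c.i.\ scheme $C$ of pure dimension $d$, projective over $X$ and containing $\Gamma$ as a closed $X$-subscheme, and an affine open set $C^\circ\supset\Gamma$, with the following properties.
\begin{enumerate}
\item The pairs $(F_i,f_i)$ extend to $C^\circ$ in such a way that $\Gamma_i$ is still open and closed in $Z(f_i)$. If $F_i$ is the pull-back of a bundle on $X$, its extension is the pull-back of the same bundle.
\item $C\setminus\Gamma$ is smooth.
\item If $d\leq n$, then $C$ is finite over $X$. If $d=n+1$, then $C$ is flat over $X$ and its fibers are geometrically irreducible curves.
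\end{enumerate}
One can also require that finitely many given line bundles on $\Gamma$ extend to $C$. If $(F_1,f_1)=(t^*\OO(2),t_0t_1)$ for some $t:\Gamma\to\Proj^1$, one can further require that $t$ extends to $C$, that $t_0t_1$ is regular on $C$ and that it is the extension of $f_1$.
\end{proposition}

\begin{proof}
We first embed $\Gamma$ as a closed subscheme of $X\times B$, with $B$ smooth, affine and geometrically connected, in such a way that all the data extend and $\bigoplus f_i$ becomes transverse to the zero section. We take $B$ to be a product. Every bundle on the affine scheme $\Gamma$ is the image of an idempotent matrix, so it extends once the variety of idempotents of the appropriate size and rank is a factor of $B$. The extension of $F_i$ is a quotient of some $\OO^a$. We lift $f_i$ to $a$ functions on $\Gamma$, add the corresponding factor $\mathbb A^a$ and extend $f_i$ as the image of the coordinate vector. If $t$ is given, it lifts to the variety of $2\times2$ idempotents of rank 1, which is smooth over $\Proj^1$, and we use this factor to extend $t$ and $f_1$. A last affine space factor makes the map a closed embedding.

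Let $I$ be the ideal of $\Gamma$ and for $\gamma\in\Gamma$ set $J_\gamma=\bigcap_{\Gamma_i\ni\gamma}(f_i)$. Since $\Gamma_i$ is open and closed in $Z(f_i)\cap\Gamma$, these ideals define a coherent quotient $\NN=I/(I^2+J)$ of $I/I^2$. It is locally free of rank $q=n+\dim B-d$. This is lemma \ref{lem local} at the points which lie on two of the $\Gamma_i$, while at the other points $\Gamma$ is regularly embedded in the smooth scheme $Z(f_i)$.

We may assume that $\NN$ is free. Indeed, adding a factor $B'$ by means of a morphism $\Gamma\to B'$ replaces $\NN$ with $\NN\oplus\Omega^1_{B'}|_\Gamma$. Write $\NN$ as the pull-back of a bundle $\mathcal U$ on a variety of idempotents $B_0$, choose $\mathcal V$ such that $\mathcal U\oplus\Omega^1_{B_0}\oplus\mathcal V$ is free, and map $\Gamma$ to the zero section of $B'={\rm Spec\,Sym}\,\mathcal V$. We can therefore fix $g_1,\ldots,g_q\in I$ which lift a basis of $\NN$.

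By resolution of singularities $B$ has a smooth projective compactification $\overline B$, to which $t$ extends, with a very ample line bundle $H$ and a section $\eta$ such that $B=\{\eta\neq0\}$. (Take a projective closure and blow up centers contained in the hyperplane at infinity.) Line bundles extend from $B$ to $\overline B$. Being finite over $X$, the scheme $\Gamma$ is closed in $P=X\times\overline B$. We now choose, one after the other, sections $G_j$ of $H^m$ on $P$, with $m=m_j\gg0$, general among those which satisfy
$$G_j\equiv\eta^mg_j\pmod{I^2}\ .$$
Such sections exist by Serre vanishing, and $I^2\otimes H^m$ is globally generated. Set $P_j=Z(G_1,\ldots,G_j)$ and $b=\dim B$. By Bertini's theorem $P_j\setminus\Gamma$ is smooth of codimension $j$ and, if $t$ is given, transverse to $Z(t_0t_1)$.

We claim that the fibers of $P_j\to X$ are geometrically irreducible of dimension $b-j$ for $j<b$, and finite for $j\geq b$. Suppose that this holds for $j-1<b$ and fix a geometric point $x$ of $X$. The sections of $H^m$ on $\overline B$ for which the claim fails over $x$ have codimension at least $m-1$. This is Benoist's theorem if $j<b$, and if $j=b$ it holds because containing a curve imposes at least $m+1$ conditions. On the other hand, if $\OO_P/I^2$ is generated by $\lambda$ elements as an $\OO(X)$-module, then the restrictions to the fiber over $x$ of the allowed sections $G_j$ fill an affine subspace of codimension at most $\lambda$. Thus the choices which are bad over $x$ have codimension at least $m-1-\lambda$, which exceeds $n$ for $m$ large. The bad pairs $(x,G_j)$ form a constructible set, so a general choice is bad over no point of $X$.

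Set $C=P_q$ and $C^\circ=C\cap(X\times B)$. As $\dim\Gamma<d$, the scheme $C$ is a complete intersection of pure dimension $d$ on which $t_0t_1$ is regular, and (2) holds. Since $q=b+n-d$, the claim gives (3); flatness is automatic for an equidimensional morphism from a Cohen-Macaulay scheme to a smooth one. Finally, the functions $G_j/\eta^{m_j}$ lift a basis of $\NN$, so near $\Gamma_i$ they generate its ideal together with $f_i$. This is (1).
\end{proof}

\subsection{Cycles modulo pencils}

We now introduce the groups in which our computations take place. They are defined without any double point relation or formal group law, and we will prove a substitute for each.

\begin{definition}
Let $d\leq n-1$. A {\rm pencil of $d$-cycles} is a finite $(d+1)$-cycle $W$ with a morphism $t:W\to\Proj^1$ whose fibers $W_0$ and $W_\infty$ are effective Cartier divisors.

We denote by $\PP_d^\ell(X)$ the abelian group generated by the isomorphism classes $[Z;\LL]$ of finite $d$-cycles with a sequence $\LL$ of $\ell$ line bundles, subject to additivity for disjoint unions and to the relations $[W_0;\LL]=[W_\infty;\LL]$ for all pencils $W$ with $\ell$ line bundles $\LL$.
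\end{definition}

Note that the total space of a pencil is required to be finite over $X$, and not merely over $X\times\Proj^1$.

\begin{lemma}\label{lem c1}
Let $s$ and $s'$ be regular sections of a line bundle $L$ on a finite $(d+1)$-cycle $Z$, with $d\leq n-1$. Then $Z(s)$ and $Z(s')$ are the fibers of a pencil which maps to $Z$. If $d\leq n-2$, the rule $[Z;\LL,L]\mapsto[Z(s);\LL]$ defines a homomorphism $c_1:\PP^{\ell+1}_{d+1}(X)\to\PP^\ell_d(X)$.
\end{lemma}

\begin{proof}
Choose sections $s_1,\ldots,s_{m-1}$ which generate $L$. The zero scheme of
$$s\,t_1^m+\sum_{i=1}^{m-1}s_i\,t_0^it_1^{m-i}+s't_0^m$$
in $Z\times\Proj^1$ is finite over $Z$, and it is the required pencil. So the rule does not depend on $s$. It respects the relations because a pencil is affine, so that $L$ has a section which is regular on the total space and on the two fibers.
\end{proof}

\begin{definition}
Let $D$ be a finite $(d-1)$-cycle with line bundles $\LL$ and $N$. A {\rm cap} of $(D;\LL)$ with normal bundle $N$ is a finite $d$-cycle $B$, which contains $D$ as an effective Cartier divisor with $\OO(D)|_D\simeq N$, together with an extension of $\LL$ to $B$.
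\end{definition}

\begin{lemma}\label{lem caps}
Let $1\leq d\leq n-1$.
\begin{enumerate}
\item Every finite $(d-1)$-cycle $(D;\LL)$ has a cap with any prescribed normal bundle, and there is a pencil both of whose fibers are isomorphic to $(D;\LL)$.
\item Let $(W;\LL,N)$ be a pencil of $(d-1)$-cycles and let $B_0,B_\infty$ be caps of $(W_0;\LL)$ and $(W_\infty;\LL)$ with normal bundle $N$. Then $(W;\LL)$ has a cap $B$ with normal bundle $N$ to which $t$ extends, making $B$ a pencil with fibers $B_0\sqcup R_0$ and $B_\infty\sqcup R_\infty$. Here $R_0$ and $R_\infty$ are disjoint from $W$, and $\LL$ restricts to the given bundles on $B_0$ and $B_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) apply proposition \ref{prop thick} to the $d$-configuration $\Gamma=D$ with the pair $(N,0)$. The pencil is given by lemma \ref{lem c1}, where we take both $s$ and $s'$ to be the canonical section of $\OO(D)$ on a cap.

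For (2) glue $\Gamma_1=B_0\sqcup B_\infty$ to $\Gamma_2=W$ along $W_0\sqcup W_\infty$. The bundles $\LL$ glue, and $t$ extends by the constants $0$ and $\infty$. Set $f_1=t_0t_1$. Let $(F_2,f_2)$ be glued from $(N,0)$ on $W$ and from $\OO(W_i)$ with its canonical section on $B_i$. This is a $(d+1)$-configuration, and proposition \ref{prop thick} provides $B$.
\end{proof}

\begin{proposition}\label{prop excision}
For $1\leq d\leq n-1$ there is a homomorphism $\varepsilon:\PP^2_{d-1}(X)\to\PP^0_d(X)$ such that
$$\varepsilon[D;N,N']=[A\cup_DB]-[A]-[B]$$
whenever $A$ and $B$ are caps of $D$ with normal bundles $N$ and $N'$.
\end{proposition}

\begin{proof}
Let $(W;N,N')$ be a pencil and choose caps $A_i$, $B_i$ of its fibers. Extend them to caps $A$, $B$ of $W$ by lemma \ref{lem caps} (2), with fibers $A_i\sqcup R_i$ and $B_i\sqcup R'_i$. By corollary \ref{cor glue} the scheme $A\cup_WB$ is a pencil. Since $t_0$ and $t_1$ are regular on $W$, its fibers are $(A_i\cup_{W_i}B_i)\sqcup R_i\sqcup R_i'$. Comparing the three pencils, we see that $[A_i\cup_{W_i}B_i]-[A_i]-[B_i]$ takes the same value for $i=0$ and $i=\infty$. If we apply this to a pencil with isomorphic fibers we obtain the independence of the caps. The general case then shows that the relations are respected.
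\end{proof}

\begin{proposition}\label{prop poly}
Set $a_j=(-1)^{j+1}\binom nj$. For a finite $d$-cycle $Z$ with $d\leq n-1$ and line bundles $\LL,L,M$ on $Z$ one has
$$[Z;\LL,L]=\sum_{j=1}^na_j\,[Z;\LL,L\otimes M^j]\ .$$
\end{proposition}

\begin{proof}
We prove by induction on $d$, for all $\ell$, the following statement. If $m>d$ and a homomorphism $\Phi$ defined on $\PP_d^{\ell+m}(X)$ vanishes on $[Z;\LL,M_1,\ldots,M_m]$ whenever some $M_i$ is trivial, then $\Phi=0$. For $d=0$ all line bundles are trivial. For $d>0$ and a finite $(d-1)$-cycle $D$, set
$$\Phi'[D;\LL,N,M_1,\ldots,M_{m-1}]=\Phi[B;\LL,M_1,\ldots,M_{m-1},\OO(D)]\ ,$$
where $B$ is a cap with normal bundle $N$. In lemma \ref{lem caps} (2) the bundle $\OO(W)$ is trivial on $R_0$ and $R_\infty$, so the right hand side takes the same value at the two ends of a pencil. As in the previous proof, it follows that $\Phi'$ is a well defined homomorphism. It vanishes when some $M_i$ is trivial, since that bundle can be extended trivially. Hence $\Phi'=0$ by induction. Every finite $d$-cycle is a cap of the zero scheme of a regular section of $M_m$, so $\Phi=0$.

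It remains to apply the statement with $m=n$ to
$$\Phi[Z;\LL,L,M_1,\ldots,M_n]=\sum_{S\subset\{1,\ldots,n\}}(-1)^{|S|}\Big[Z;\LL,L\otimes\bigotimes_{i\in S}M_i\Big]$$
and to set all the $M_i$ equal to $M$.
\end{proof}

\section{From cobordism relations to pencils}\label{sec moving}

A relation in $\Omega_d(X)$ involves schemes which are projective, but in general not finite, over $X$. In this section we show how to replace it by a pencil. We assume throughout that $0\leq d\leq n-2$.

\subsection{Intersection classes of line bundles}

Let $\YY$ be projective over $X$. We call a line bundle on $\YY$ \emph{positive} if it is a tensor product of $n+1$ very ample line bundles. Positivity is preserved by tensor products and by restriction to closed subschemes.

\begin{lemma}\label{lem general}
Fix finitely many closed subschemes $S\subset\YY$. A general section of a positive line bundle vanishes on no irreducible component of any $S$, and on no positive dimensional component of any fiber of any $S\to X$.
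\end{lemma}

\begin{proof}
The first statement holds because the bundle is globally generated. Its sections separate any $n+2$ points of a geometric fiber, so vanishing on a positive dimensional component of a given fiber imposes more than $n=\dim X$ conditions.
\end{proof}

In this subsection generality will only be used through this lemma. In particular, general sections may be taken on any larger projective $X$-scheme on which the bundles are positive.

\begin{definition}
Let $c\geq1$. We say that $\YY$ is {\rm $c$-admissible} if it is l.c.i.\ of pure dimension $d+c$ and all its fibers over $X$ have dimension less than $c$. A sequence of at most $c$ sections of line bundles on $\YY$ is {\rm good} if any $j$ of them cut a scheme of dimension at most $d+c-j$, whose fibers have dimension at most $\max(c-1-j,0)$.
\end{definition}

Let $\YY$ be $c$-admissible. A good sequence of length $c-1$ cuts a finite $(d+1)$-cycle. By lemma \ref{lem general}, a good sequence of length less than $c$ stays good when one adds a general section of a positive bundle. For positive $L_1,\ldots,L_c$ we can therefore choose a good sequence of sections $s_i$ of $L_i$ and set
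$$\langle\YY;L_1,\ldots,L_c\rangle=[Z(s_1,\ldots,s_c)]\in\PP_d^0(X)\ .$$
This class does not depend on the sections. Two good sequences which differ in one place give the same class by lemma \ref{lem c1}, and any two can be changed into a common general sequence one place at a time. If $\YY$ carries $\ell$ further line bundles, the same definition gives a class in $\PP^\ell_d(X)$, and all that follows applies to it.

If $W$ is cut by a good sequence of sections of $L_2,\ldots,L_c$, then
\begin{equation}\label{eq one}
\langle\YY;L_1,\ldots,L_c\rangle=c_1[W;L_1]\ .
\end{equation}
Applying proposition \ref{prop poly} in each variable, we obtain for every positive $A$
\begin{equation}\label{eq extend}
\langle\YY;L_1,\ldots,L_c\rangle=\sum_{1\leq j_1,\ldots,j_c\leq n}a_{j_1}\cdots a_{j_c}\,\langle\YY;L_1\otimes A^{j_1},\ldots,L_c\otimes A^{j_c}\rangle\ .
\end{equation}
For \emph{arbitrary} line bundles $L_i$ we take (\ref{eq extend}) as the definition of the left hand side, choosing a positive $A$ such that all $L_i\otimes A$ are positive. Two choices $A$, $A'$ give the same result, as one sees by expanding with respect to both.

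\begin{lemma}\label{lem restrict}
Let $\YY$ be $c$-admissible and let $D_1,\ldots,D_m$, with $1\leq m\leq c$, be effective Cartier divisors. Suppose that $D_1\cap\cdots\cap D_j$ is empty or of pure codimension $j$ for $j\leq m$, and that it is $(c-j)$-admissible for $j<m$. If $L_{m+1},\ldots,L_c$ are positive and $s_{m+1},\ldots,s_c$ are general sections, then
$$\langle\YY;\OO(D_1),\ldots,\OO(D_m),L_{m+1},\ldots,L_c\rangle=[D_1\cap\cdots\cap D_m\cap Z(s_{m+1},\ldots,s_c)]\ .$$
\end{lemma}

\begin{proof}
Suppose first that $L_2,\ldots,L_c$ are positive and that $L_1$ is arbitrary. Summing over $j_2,\ldots,j_c$ in (\ref{eq extend}) gives
$$\langle\YY;L_1,\ldots,L_c\rangle=\sum_ja_j\,\langle\YY;L_1\otimes A^j,L_2,\ldots,L_c\rangle=\sum_ja_j\,c_1[W;L_1\otimes A^j]=c_1[W;L_1]\ ,$$
so (\ref{eq one}) still holds. A general $W$ meets $D_1$ properly, and this proves the case $m=1$. If $m\geq2$, the divisor $D_1$ is $(c-1)$-admissible and we have just shown that
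$$\langle\YY;\OO(D_1),L_2,\ldots,L_c\rangle=\langle D_1;L_2,\ldots,L_c\rangle$$
for positive $L_2,\ldots,L_c$. By (\ref{eq extend}) this holds for all $L_2,\ldots,L_c$, and we conclude by induction on $m$.
\end{proof}

\subsection{A chain of blow-ups of the diagonal}

We now attach an admissible scheme to every cobordism cycle. Fix a smooth projective compactification $\Xb$ of $X$ and let $\mathbf B$ be the blow-up of $\Xb\times\Xb$ along the diagonal. Both $\mathbf B$ and its exceptional divisor are smooth over each of the two factors. Let
$$K=X\times_{\Xb}\mathbf B\times_{\Xb}\cdots\times_{\Xb}\mathbf B$$
be the scheme of chains $(b_1,\ldots,b_n)$ in which $b_i\in\mathbf B$ lies over $(x_{i-1},x_i)$ and $x_0\in X$. Let $D_i\subset K$ be the divisor on which $b_i$ is exceptional. For a morphism $g:Z\to\Xb$ with $Z$ smooth and projective we set $K_Z=K\times_{\Xb}Z$, the fiber product being taken along $x_n$. We regard $K_Z$ as a projective $X$-scheme by means of $x_0$. It is smooth of dimension $n^2+\dim Z$, and the $D_i$ pull back to smooth divisors meeting transversally, for which we keep the same names.

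\begin{lemma}\label{lem fibers}
The fibers of $K_Z\to X$ have dimension at most $n^2-n+\dim Z$. If $\dim Z<n$ and $g$ has finite fibers over $X$, then for $j<n$ the fibers of $D_1\cap\cdots\cap D_j\subset K_Z$ have dimension less than $n^2-j$.
\end{lemma}

\begin{proof}
For $S\subset\{1,\ldots,n\}$ consider the stratum of $K$ formed by the points which lie on $D_i$ exactly for $i\in S$. It is a $(\Proj^{n-1})^{|S|}$-bundle over an open subset of $\Xb^{\,n+1-|S|}$. If $|S|<n$, then $(x_0,x_n)$ maps it smoothly to $X\times\Xb$, with relative dimension $n^2-n-|S|$. So its contribution to a fiber of $K_Z$ has dimension at most $n^2-n-|S|+\dim Z$. If $|S|=n$, its contribution to the fiber over $x$ is $(\Proj^{n-1})^n\times g^{-1}(x)$. Both statements follow.
\end{proof}

In particular $K_Z$ is $n^2$-admissible when $\dim Z=d$, however large the fibers of $g$ may be. Fix a sequence $\mathbf M$ of $n^2$ line bundles on $K$ and set
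$$\mu(Z)=\langle K_Z;\mathbf M\rangle\in\PP^0_d(X)\ .$$

\begin{proposition}\label{prop mu}
The assignment $\mu$ defines a homomorphism $\Omega_d(\Xb)\to\PP_d^0(X)$.
\end{proposition}

\begin{proof}
It is additive, so by ($\Omega$4) we only have to consider a double point degeneration $W$, with $A,B,D,N$ as there. The normal bundle of $D$ in $B$ is $N^\vee$. Let $\LL$ be a sequence of $n^2$ positive line bundles on $K_W$. By lemmas \ref{lem general} and \ref{lem fibers}, general sections of $\LL$ cut on $K_W$ a finite $(d+1)$-cycle $W^\flat$, and they form good sequences on $K_{W_\infty}$, $K_A$, $K_B$ and $K_D$. Denote by $W_\infty^\flat$, $A^\flat$, $B^\flat$, $D^\flat$ the cycles which they cut on these schemes. Then $W^\flat$ is a pencil. Its fiber over $\infty$ is $W^\flat_\infty$. Its fiber over $0$ is the sum of the Cartier divisors $A^\flat$ and $B^\flat$, which meet properly, so it equals $A^\flat\cup_{D^\flat}B^\flat$. Proposition \ref{prop excision} gives
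$$\langle K_{W_\infty};\LL\rangle=\langle K_A;\LL\rangle+\langle K_B;\LL\rangle+\varepsilon\langle K_D;\LL\rangle\ ,$$
where $\langle K_D;\LL\rangle\in\PP^2_{d-1}(X)$ is formed with the further bundles $N,N^\vee$. (For $d=0$ the last term is absent.) By (\ref{eq extend}) the identity holds for every $\LL$, and hence
\begin{equation}\label{eq dp}
\mu(W_\infty)=\mu(A)+\mu(B)+\varepsilon\langle K_D;\mathbf M\rangle\ .
\end{equation}

The last term depends only on $D\to\Xb$ and on $N$, so we can compute it from another degeneration. Embed $D$ in $P=\Proj_D(\OO\oplus N)$ as the section with normal bundle $N$ and blow up $P\times\Proj^1$ along $D\times\{0\}$. The fiber over $\infty$ is $P$, and the fiber over $0$ consists of two copies of $P$ meeting along $D$. For this family (\ref{eq dp}) gives $\varepsilon\langle K_D;\mathbf M\rangle=-\mu(P)$. With this value (\ref{eq dp}) becomes the double point relation.
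\end{proof}

\begin{theorem}\label{th moving}
Let $Z\subset X$ be a smooth closed subscheme of pure dimension $d\leq n-2$ and let $m,\nu\geq1$ be integers. If $m[Z\to X]=0$ in $\Omega_d(X)$, then there exist a cover $X'\to X$ of degree congruent to 1 modulo $\nu$ and a pencil $W$ such that, as $X$-schemes,
$$W_0\simeq(Z\times_XX')^{\sqcup m}\sqcup W_\infty\ .$$
\end{theorem}

\begin{proof}
By resolution of singularities we can choose $\Xb$ so that the closure $\overline Z$ of $Z$ is smooth. Let $H$ be very ample on $K$ and let $a$ be a multiple of $\nu$ so large that all the bundles $H_i=H^a\otimes\OO(-D_i)$ are positive. We take for $\mathbf M$ the bundles $\OO(D_1),\ldots,\OO(D_n)$ followed by $n-1$ copies of each $H_i$.

Choose general sections on $K$ of these last $n^2-n$ bundles. The intersection $D_1\cap\cdots\cap D_n\subset K$ is a $(\Proj^{n-1})^n$-bundle over $X$ on which $x_0=x_n$. The sections cut on it a scheme $X'$ of pure dimension $n$, which is smooth by Bertini's theorem and finite over $X$ by lemma \ref{lem general}. Since $\OO(-D_i)$ restricts on each fiber to $\OO(1)$ of the $i$-th factor, the degree of $X'$ is congruent to 1 modulo $\nu$.

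By lemma \ref{lem fibers} we can apply lemma \ref{lem restrict} to the closed subscheme $K_{\overline Z}\subset K$, and we find $\mu(\overline Z)=[Z\times_XX']$. We can also apply it to $K_{Z'}$ for any smooth projective $Z'$ which maps into $\Xb\setminus X$. In this case $D_1\cap\cdots\cap D_n$ is empty, so $\mu(Z')=0$. By ($\Omega$2) the class $m[\overline Z\to\Xb]$ is a combination of such classes $[Z'\to\Xb]$. Therefore proposition \ref{prop mu} gives
$$m[Z\times_XX']=0\quad\text{in }\PP^0_d(X)\ .$$

This means that, in the free abelian group on connected finite $d$-cycles, $m[Z\times_XX']$ is a sum of terms $\pm([W_0]-[W_\infty])$. We remove the signs by exchanging $0$ and $\infty$, and we take the disjoint union of the pencils involved.
\end{proof}

\section{Vanishing of cobordism classes and removal of degeneracy loci}\label{sec main}

In this section we construct the covers announced in the introduction. We first deal with the top Chern class, then with the Thom-Porteous classes, and finally we show that neither result specializes to connected $K$-theory.

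\subsection{The relative curve associated to a pencil}

\begin{proposition}\label{prop curve}
Let $E$ be a vector bundle of rank $r$ on $X$, with $1\leq r\leq n$. Let $X'\to X$ be a cover of degree $\delta$ and let $s'$ be a regular section of $E$ on $X'$. Suppose that there is a pencil $W$ of $(n-r)$-cycles with $W_0\simeq Z(s')\sqcup W_\infty$ over $X$. Then for every $a\gg0$ there is a cover of $X$ of degree $a\delta$ on which $E$ has a nowhere vanishing section.
\end{proposition}

\begin{proof}
We begin by realizing $W_\infty$ as part of a zero scheme of $E$. Proposition \ref{prop thick}, applied to the $n$-configuration $W_\infty$ with the pair $(E,0)$, gives a finite $n$-cycle $T\supset W_\infty$, smooth away from $W_\infty$, and a section of $E$ which defines $W_\infty$ in a neighborhood of it. As $T$ is affine, there is a global section $s_T$ which agrees with this one modulo the square of the ideal of $W_\infty$. For a general such section
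$$Z(s_T)=W_\infty\sqcup R\ ,\qquad\dim R\leq n-r\ .$$
Choose a general function $\varphi$ on $T$ which restricts to $0$ on the scheme $R$ and to $1$ on the scheme $W_\infty$. Then $D=Z(\varphi)$ is an effective Cartier divisor which contains $R$ and misses $W_\infty$.

Next we build a configuration. Set $Y^+=X'\sqcup T$ and let $Y^-$ be a second copy of $T$. Glue $Y^+$ and $Y^-$ along the two copies of $D$. Then attach $W$, by identifying $W_0$ with $Z(s')\sqcup W_\infty\subset Y^+$ and the fiber $W_\infty$ with $W_\infty\subset Y^-$. Call the result $\Gamma$. Let $\Lambda$ be the line bundle which is trivial on $Y^+\cup Y^-$ and equals $t^*\OO(1)$ on $W$, glued by the trivialization $t_1$ along $W_0$ and by the trivialization $t_0$ along $W_\infty$. We define sections $u^\pm$ of $\Lambda$ and $s$ of $E$ by the following table.
$$
\begin{array}{c|cccc}
 & X'\subset Y^+ & T\subset Y^+ & Y^- & W\\ \hline
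u^+ & 0&0&\varphi&t_0\\
u^- & 1&\varphi&0&t_1\\
s & s'&s_T&s_T&0
\end{array}
$$
They agree along the three gluing loci, which are pairwise disjoint. One has $Z(u^\pm)=Y^\pm$, and $Z(s)$ is the disjoint union of $W$ and of a scheme supported on $R$. Thus $\Gamma$, with the subschemes $Y^+$, $Y^-$ and $W$, is an $(n+1)$-configuration.

Let $C\supset C^\circ\supset\Gamma$ be the relative curve provided by proposition \ref{prop thick}. The schemes $Y^\pm$ are effective Cartier divisors on $C$, and $s$ extends to a section of $E$ on $C^\circ$ with $Z(s)=W\sqcup S$ for some scheme $S$. Moreover $C$ is smooth away from $W$: this holds outside $\Gamma$ by construction, and along $Y^\pm\setminus W$ because these divisors are smooth there. Consider
$$M=\OO_C(Y^+-Y^-)\ .$$
Both $Y^\pm$ are finite and flat over $X$, so $M$ has degree $\delta>0$ on every fiber. Since the fibers are irreducible and $X$ is affine, $M$ is ample.

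Choose a closed subscheme $\Sigma'\subset C$ with support $S\cup(C\setminus C^\circ)$ such that $\Sigma'\cap C^\circ=S$, and set $\Sigma=W\sqcup\Sigma'$. We claim that $M$ is trivial on $\Sigma$. On $W$ it equals $\OO(W_0-W_\infty)$, which is trivial. The intersections $Y^+\cap\Sigma'$ and $Y^-\cap\Sigma'$ are the two copies of $R$, and these are the same subscheme of $C$ because $R\subset D$. Along $R$ each of the sequences $(s,u^\pm)$ cuts a subscheme of codimension $r+1$ in the Cohen-Macaulay scheme $C$, so $u^+$ and $u^-$ are not zero divisors on $S$. Hence $R$ is a Cartier divisor on $\Sigma'$ and
$$\OO_C(Y^+)|_{\Sigma'}\simeq\OO_{\Sigma'}(R)\simeq\OO_C(Y^-)|_{\Sigma'}\ ,$$
which proves the claim.

For $a\gg0$ the sheaf $I_\Sigma\otimes M^a$ is globally generated and has no $H^1$. A trivialization of $M^a$ on $\Sigma$ therefore lifts to $C$. Let $Y$ be the zero scheme of a general lift. It is disjoint from $\Sigma$, so it is smooth by Bertini's theorem. It is projective over $X$ and closed in the affine scheme $C^\circ$, so it is finite over $X$. Being a Cartier divisor which contains no fiber, it is flat of degree $a\delta$. Finally $Y\subset C^\circ\setminus Z(s)$, so $s$ restricts to a nowhere vanishing section of $E$ on $Y$.
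\end{proof}

\subsection{The top Chern class}

\begin{theorem}\label{th euler}
Let $E$ be a vector bundle of rank $r$ on $X$, with $1\leq r\leq n$.
\begin{enumerate}
\item Suppose that $m\,c_r(E)=0$ in $\Omega^r(X)$, with $m\geq1$. Then for every $\nu\geq1$ there exist $\delta\equiv1\pmod\nu$ and a cover of degree $m\delta$ on which $E$ has a nowhere vanishing section.
\item Let $Y\to X$ be proper, surjective and generically finite of degree $\delta$, with $Y$ integral. If $E$ has a nowhere vanishing section on $Y$, then $\delta^{\,n-r+1}c_r(E)=0$ in $\Omega^r(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let us prove (1). If $r=1$, passing to the Chow ring shows that $E^{\otimes m}$ is trivial, and the associated $\mu_m$-torsor is a cover of degree $m$ which trivializes $E$. Suppose that $r\geq2$. As $X$ is affine, a general section of $E$ is transverse to the zero section, and its zero scheme $Z$ satisfies $m[Z\to X]=0$ by ($\Omega$3). Take $X'$ and $W$ as in theorem \ref{th moving}, and apply proposition \ref{prop curve} to the disjoint union of $m$ copies of $X'$, with $a\equiv1\pmod\nu$.

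For (2), by Chow's lemma and resolution of singularities we may assume that $Y$ is smooth and projective over $X$. By ($\Omega$1) we have
\begin{equation}\label{eq degree}
[Y\to X]=\delta-\theta\ ,\qquad\theta\in\sum_{i>0}\Laz^{-i}\cdot\Omega^i(X)\ .
\end{equation}
The class $c_r(E)$ vanishes on $Y$, so the projection formula gives $\delta\,c_r(E)=\theta\,c_r(E)$. It now suffices to observe that $\theta^{\,n-r+1}c_r(E)=0$, since $\Omega^i(X)=0$ for $i>n$.
\end{proof}

\begin{corollary}\label{cor local}
Let $E$ be a vector bundle of rank $r\geq1$ on $X$ and let $p$ be a prime. Then $c_r(E)=0$ in $\Omega^r(X)\otimes\ZZ_{(p)}$ if and only if $E$ has a nowhere vanishing section on a connected cover of degree prime to $p$.
\end{corollary}

\begin{proof}
For $r>n$ both conditions hold, as a general section has no zeros. Otherwise apply the theorem with $\nu=p$, and note that a cover of degree prime to $p$ has a connected component with the same property.
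\end{proof}

\begin{proof}[Proof of theorem A]
Assume (1). By the corollary, the degrees of the covers on which $E$ has a nowhere vanishing section have greatest common divisor 1. They are closed under addition, so they include all large integers. This is (2). The connected components of two covers of consecutive degrees give (3). Finally (3) implies (1), by part (2) of theorem \ref{th euler} if $r\leq n$ and by ($\Omega$1) if $r>n$.
\end{proof}

\subsection{The converse to the Thom-Porteous formula}

Let $E$ and $F$ be vector bundles of ranks $e\leq f$ on $X$. As usual, the classes $c_i(F-E)$ are the coefficients of $c_t(F)/c_t(E)$. We denote by $F_\Omega$ the formal group law of $\Omega^*$ and by $\chi$ its inverse.

\begin{lemma}\label{lem unit}
For a line bundle $L$ the classes $c_f(F\otimes L^\vee)$ and $c_f(F-L)$ differ by a unit of the cobordism ring.
\end{lemma}

\begin{proof}
If the $x_i$ are the Chern roots of $F$ and $y=c_1(L)$, the two classes are $\prod_iF_\Omega(x_i,\chi(y))$ and $\prod_i(x_i-y)$. The series $F_\Omega(x,\chi(y))$ vanishes for $x=y$, so it equals $(x-y)\,u(x,y)$ with $u(0,0)=1$. The product $\prod_iu(x_i,y)$ is symmetric in the $x_i$, and it is the required unit.
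\end{proof}

\begin{remark}
Let $L\subset E$ be the tautological line on the bundle $\Proj$ of lines of $E$. For a general $h$, the standard resolution of $D_{e-1}(h)$ is the zero scheme of $L\to F$ on $\Proj$. By the lemma its class in $\Omega^f(\Proj)$ is, up to a unit,
$$\sum_{j=0}^{e-1}c_{f-j}(F-E)\,c_j(E/L)\ .$$
The classes $c_j(E/L)$ form a basis of $\Omega^*(\Proj)$ over $\Omega^*(X)$, and the $c_i(F-E)$ with $i>f$ lie in the ideal generated by those with $f-e<i\leq f$. So the condition in theorem B says exactly that the cobordism class of this resolution vanishes at $p$.
\end{remark}

\begin{proof}[Proof of theorem B]
Suppose that $E$ is a subbundle of $F$ on a cover $Y$ of degree prime to $p$. On $Y$ the classes $c_i(F-E)=c_i(F/E)$ vanish for $i>f-e$. By (\ref{eq degree}) the class $[Y\to X]$ is a unit in $\Omega^*(X)\otimes\ZZ_{(p)}$, so the projection formula shows that they vanish in this ring.

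We prove the converse by induction on $e$, the case $e=0$ being trivial. We are free to replace $X$ with a connected cover of degree prime to $p$. Take $a\geq n+1$ prime to $p$. By lemma \ref{lem general} and Bertini's theorem, $e-1$ general sections of $\OO(a)$ cut on the bundle of lines of $E$ a cover of degree $a^{e-1}$. We may therefore assume that $E$ has a line subbundle $L$. From
$$c_t(F-L)=c_t(F-E)\,c_t(E/L)$$
we see that $c_f(F-L)$ vanishes at $p$. By lemma \ref{lem unit} and corollary \ref{cor local} we may then assume that $L$ is also a subbundle of $F$. Since the base is affine, $E\simeq L\oplus E'$ and $F\simeq L\oplus F'$. As $c_t(F'-E')=c_t(F-E)$, the inductive hypothesis applies to $E'$ and $F'$.
\end{proof}

\begin{corollary}
Two vector bundles on $X$ with the same class in $K^0(X)$ become isomorphic on a cover of each sufficiently large degree. In particular a stably trivial bundle becomes trivial on such covers.
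\end{corollary}

\begin{proof}
Here $e=f$ and $c_t(F-E)=1$. Apply theorem B to every prime and take disjoint unions.
\end{proof}

\subsection{Comparison with connected $K$-theory}

Connected $K$-theory is the theory $CK^*=\Omega^*\otimes_\Laz\ZZ[\beta]$ attached to the formal group law $u+v-\beta uv$. It specializes to both the Chow ring and the Grothendieck ring. We conclude by showing that it does not detect the obstruction of theorem A. The example uses a phenomenon of height 2 of the kind which underlies Davis's non-immersion theorem for real projective spaces \cite{Davis}.

\begin{proposition}
Over every field of characteristic 0 there exist a smooth affine variety $X$ and a vector bundle $E$ of rank 4 on $X$ such that $c_4(E)=0$ in $CK^4(X)$, although $E$ has no nowhere vanishing section on any cover of odd degree.
\end{proposition}

\begin{proof}
Let $U$ be the complement of the zero section in $\OO(2)$ over $\Proj^{m-1}$. Let $X$ be an affine torsor under a vector bundle over $U\times U\times\Proj^1$, as provided by Jouanolou's trick. Write $[2](x)=F_\Omega(x,x)$. By the projective bundle formula, homotopy invariance and ($\Omega$2),
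$$\Omega^*(X)=\Laz[x,y,z]/\big(x^m,\,y^m,\,z^2,\,[2](x),\,[2](y)\big)\ ,$$
where $x,y,z$ are the first Chern classes of the bundles $L,M,N$ given by $\OO(1)$ on the three factors. Set
$$E=L\oplus M\oplus(L\otimes M)\oplus N^2\ ,\qquad\text{so that}\qquad c_4(E)=2xy\,F_\Omega(x,y)\cdot z\ .$$
In $CK^*(X)$ one has $2x=\beta x^2$ and $2y=\beta y^2$. Hence
$$2xy(x+y-\beta xy)=\beta x^2y^2+\beta x^2y^2-2\beta x^2y^2=0\ .$$

Let now $R$ be the ring of integers of the unramified quadratic extension of $\mathbb Q_2$ and let $G$ be the Lubin-Tate formal group law over $R$ with $[2](x)=2x+x^4$ \cite{LT}. Choose two distinct non-zero roots $\xi,\xi'$ of this polynomial. They are distinct points of order 2, so $G(\xi,\xi')\neq0$. Evaluating at $(\xi,\xi')$ shows that $2xy\,G(x,y)$ is non-zero in the Noetherian local ring
$$A=R[[x,y]]/(2x+x^4,\,2y+y^4)\ .$$
By Krull's intersection theorem it is non-zero in $A/(x^m,y^m)$ for $m$ large. The law $G$ defines a ring homomorphism $\Omega^*(X)\otimes\ZZ_{(2)}\to A[z]/(x^m,y^m,z^2)$, and so $c_4(E)\neq0$ in $\Omega^4(X)\otimes\ZZ_{(2)}$. The statement follows from corollary \ref{cor local}.
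\end{proof}

\end{document}
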